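\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\dx{\mathrm{d}}
\def\J{\mathsf{J}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cZ{\mathcal{Z}}
\def\cP{\mathcal{P}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Multicritical random partitions at every inverse temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jack measures deform Schur measures by an inverse temperature $\beta>0$. We tune their parameters to a multicritical point of order $n$ and prove, for all $\beta$ and $n$, that the largest parts fluctuate with exponent $1/(2n+1)$ and converge jointly to a point process that depends only on $\beta$ and $n$. The law of its top point is the Tracy--Widom $\beta$ distribution for $n=1$, and the higher-order Tracy--Widom distribution of Le Doussal, Majumdar and Schehr for $\beta=2$. We characterize the process by an explicit convergent series, and we find the logarithmic asymptotics of both tails of its top point, with sharp constants.
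\end{abstract}

\section{Introduction}

\paragraph{Background.}
Let $\lambda=(\lambda_1\geq\lambda_2\geq\cdots)$ denote an integer partition. Fix $\beta>0$ and put $\alpha=2/\beta$. The algebra of symmetric functions $\Lambda=\mathbb C[p_1,p_2,\dots]$ carries a scalar product for which $\|1\|=1$ and the adjoint of the power sum $p_k$ is $p_{-k}:=\alpha k\,\partial/\partial p_k$. The Jack functions are an orthogonal basis \cite[Section~VI.10]{mac}. We write $\J_\lambda$ for the Jack function of unit norm.

Let $\tau=(\tau_1,\tau_2,\dots)$ be a finitely supported real sequence, and let $\theta>0$. The associated \emph{Jack measure} \cite{bo05,moll} is
\begin{equation}\label{eq:jack}
\P(\lambda)=Z^{-1}\,\J_\lambda[\theta\tau]^2,\qquad Z=\exp\sum_{k\geq1}\frac{\theta^2\tau_k^2}{\alpha k},
\end{equation}
where the bracket denotes the specialization $p_k\mapsto\theta\tau_k$. We are interested in the largest parts of $\lambda$ as $\theta\to\infty$. The Baik--Deift--Johansson theorem \cite{bdj} covers $\beta=2$ and $\tau=(1,0,0,\dots)$. It has been extended in two different directions.

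\begin{ex}\label{ex:planch}
For $\tau=(1,0,0,\dots)$ and any $\beta$, \eqref{eq:jack} is the poissonized Jack--Plancherel measure, which is a discrete log-gas. Guionnet and Huang \cite{gh} proved for $\beta\geq1$ that the largest parts fluctuate on the scale $\theta^{1/3}$ and converge to the Airy$_\beta$ process. This is the process of the negated eigenvalues of the stochastic Airy operator of Ram\'irez, Rider and Vir\'ag \cite{rrv}.
\end{ex}

\begin{ex}\label{ex:schur}
For $\beta=2$ and any $\tau$, \eqref{eq:jack} is a Schur measure \cite{oko}, which is determinantal. Betea, Bouttier and Walsh \cite{bbw,bbwlong} showed that $\tau$ can be tuned so that the scale becomes $\theta^{1/(2n+1)}$; see also \cite{kz}. The limit law of $\lambda_1$ is then a Fredholm determinant $F(2n+1;s)$, first found in \cite{ldms} and related to the Painlev\'e~II hierarchy \cite{ccg}.
\end{ex}

\paragraph{Main contribution.}
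One would like to know whether multicriticality is a peculiarity of free fermions, or whether each law $F(2n+1;\cdot)$ belongs, as the Tracy--Widom law does, to a line of universality classes indexed by $\beta$. We prove the latter. For every pair $(\beta,n)$ we construct an edge process, show that it attracts all Jack measures that are multicritical of order $n$, and compute the two tails of its top point.

To our knowledge, for $n\geq2$ and $\beta\neq2$ neither the limit nor the fluctuation exponent had been established. The tools behind the two examples do not seem to apply: we have no determinantal structure, no product formula for the weights, and no tridiagonal model. Among recent works, \cite{ak} treats multicritical shifted Schur measures and finds the $\beta=2$ limit again, while \cite{dggn,xu} treat Jack measures and processes at a generic edge. The laws considered here are not those of Claeys, Its and Krasovsky \cite{cik}, which belong to the Painlev\'e~I hierarchy.

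Our starting point is the Lax operator of Nazarov and Sklyanin \cite{ns}. Moll \cite{moll} combined it with coherent states and Toeplitz operators to obtain limit shapes and global fluctuations of Jack measures, and Xu \cite{xu} has used it to obtain an Airy limit. Series for the Laplace transforms of the Airy$_\beta$ process were derived from random walk expansions by Gorin, Xu and Zhang \cite{gxz}. At a multicritical point the corresponding walks have weights of both signs, and the new exponent comes from cancellations between them. We therefore keep the Toeplitz semigroup intact and estimate everything in operator norm. The tails come from separate Hilbert space arguments.

\paragraph{Outline.}
Section~\ref{sec:edge} contains the statements. Section~\ref{sec:lax} collects estimates on the Lax operator and on Toeplitz operators. Convergence is proved in Section~\ref{sec:proof} and the tail asymptotics in Section~\ref{sec:tails}. Section~\ref{sec:conc} lists what remains open.

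\section{Multicritical Jack measures and their edge behavior}\label{sec:edge}

The \emph{symbol} of $\tau$ is $v(\phi)=2\sum_k\tau_k\cos k\phi$. We call $\tau$ \emph{multicritical of order} $n\geq1$ if $v$ attains its maximum $b$ only at $\phi=0$ modulo $2\pi$, and
\[
v(\phi)=b-d\,\phi^{2n}+O(\phi^{2n+2}),\qquad d>0 .
\]
The order $n=1$ is the generic case.

\begin{ex}\label{ex:min}
Take $v(\phi)=\frac{n+1}{n}-\binom{2n}{n-1}^{-1}(2-2\cos\phi)^n$. At $\beta=2$ this gives the odd-even measure of \cite{bbw}. For $n=2$ we have $\tau=(1,-\frac14,0,\dots)$, $b=\frac32$ and $d=\frac14$.
\end{ex}

\begin{thm}[edge universality]\label{thm:edge}
For all $\beta>0$ and $n\geq1$ there is a random sequence of real numbers $\xi_1\geq\xi_2\geq\cdots$, tending to $-\infty$, with the following property. For every $\tau$ that is multicritical of order $n$, as $\theta\to\infty$,
\[
\left(\frac{\alpha\lambda_i-b\theta}{(d\theta)^{1/(2n+1)}}\right)_{i\geq1}\longrightarrow(\xi_i)_{i\geq1}
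\]
in the sense of finite-dimensional distributions. The law of $(\xi_i)$ is characterized by
\begin{equation}\label{eq:laplace}
\E\prod_{i=1}^k\Big(\sum_{j\geq1}e^{t_i\xi_j}\Big)=\cZ(t_1,\dots,t_k),\qquad k\geq1,\quad t_1,\dots,t_k>0,
\end{equation}
where $\cZ$ is the series defined in \eqref{eq:Z} below. It is an entire function of $\alpha$.
\end{thm}

We put $F_\beta(2n+1;s)=\P(\xi_1\leq s)$.

\begin{thm}[tails]\label{thm:tails}
For all $\beta>0$ and $n\geq1$, as $s\to+\infty$,
\begin{align}
\log F_\beta(2n+1;-s)&\sim-\frac\beta2\,\frac{n^2}{(n+1)(2n+1)}\binom{2n}{n}^{-1/n}s^{2+\frac1n},\label{eq:left}\\
\log\big(1-F_\beta(2n+1;s)\big)&\sim-\beta\,\frac{2n}{2n+1}\,\sin\Big(\frac{\pi}{2n}\Big)\,s^{1+\frac1{2n}}.\label{eq:right}
\end{align}
\end{thm}

For $n=1$ these are the tails $-\beta s^3/24$ and $-\frac23\beta s^{3/2}$ of \cite{rrv}. For $\beta=2$, \eqref{eq:left} is the leading term of the large gap asymptotics of \cite{ldms,ccg}.

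The exponents in Theorem~\ref{thm:tails} determine $n$. The square of the right constant divided by the left one is invariant under rescaling, and determines $\beta$. Thus the laws $F_\beta(2n+1;\cdot)$ are pairwise distinct, even up to location and scale. They contain the two known families:

\begin{prop}\label{prop:special}
We have $F_2(2n+1;s)=F(2n+1;s)$ for all $n$. For $n=1$ and all $\beta>0$, $(\xi_i)$ is the Airy$_\beta$ process.
\end{prop}

We now define $\cZ$. Let $K_\infty$ be the self-adjoint operator $(-\dx^2/\dx x^2)^n$ on $L^2(\R_+)$ with boundary conditions $f(0)=\dots=f^{(n-1)}(0)=0$. For $s>0$, define $u_s\in L^2(\R_+)$ by $\langle u_s,f\rangle=(e^{-sK_\infty}f)^{(n)}(0)$. Let $S_y$ be the right shift by $y>0$.

Given $\mathbf m=(m_1,\dots,m_k)\in\Z_{\geq0}^k$, list the $|\mathbf m|=\sum m_i$ \emph{letters} $(i,j)$, $1\leq j\leq m_i$, in lexicographic order. Let $\cP$ be a set of disjoint pairs of letters, and attach a variable $y_e>0$ to each $e\in\cP$. Let $O_{ij}$ be $S_{y_e}$ if $(i,j)$ is the first letter of the pair $e$, $S_{y_e}^*$ if it is the second one, and multiplication by $x$ if it is unpaired. Then $\cZ=\sum_{\mathbf m}\cZ_{\mathbf m}$, where
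\begin{multline}\label{eq:Z}
\cZ_{\mathbf m}=\sum_{\cP}\alpha^{|\cP|}(\alpha-1)^{|\mathbf m|-2|\cP|}\int_{\R_+^{\cP}}\prod_{e\in\cP}y_e\,\dx y_e\\
\times\prod_{i=1}^k\ \int_{s_0+\dots+s_{m_i}=t_i}\big\langle u_{s_0},\,O_{i1}e^{-s_1K_\infty}O_{i2}\cdots O_{im_i}u_{s_{m_i}}\big\rangle\,\dx s_1\cdots\dx s_{m_i}.
\end{multline}
All $s_j$ are positive, and the $i$-th factor is read as $\|u_{t_i/2}\|^2$ if $m_i=0$. We will see that $\sum_{\mathbf m}|\cZ_{\mathbf m}|<\infty$.

\section{The Lax operator and Toeplitz operators}\label{sec:lax}

From now on $\tau$ is multicritical of order $n$, and
\[
\ell=(d\theta)^{\frac1{2n+1}},\qquad h=1+\frac1{2n},\qquad \sigma=\sin\frac{\pi}{2n},\qquad \kappa(\phi)=\frac\theta\ell\,\big(b-v(\phi)\big).
\]
Thus $\kappa(\omega/\ell)\to\omega^{2n}$ locally uniformly in $\omega\in\mathbb C$. Positive constants $c,C$ never depend on $\theta$, which is always taken large.

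\paragraph{Coherent vectors.}
Let $\cF$ be the completion of $\Lambda$. For a sequence $a$ with $\|a\|^2:=\sum|a_k|^2/(\alpha k)<\infty$, let
\[
\Upsilon_a=\exp\Big(\sum_k\frac{a_kp_k}{\alpha k}-\frac{\|a\|^2}2\Big).
\]
This is a unit vector, and
\[
p_{-k}\Upsilon_a=a_k\Upsilon_a,\qquad \langle\J_\lambda,\Upsilon_a\rangle=e^{-\|a\|^2/2}\J_\lambda[a],\qquad |\langle\Upsilon_a,\Upsilon_{a'}\rangle|^2=e^{-\|a-a'\|^2}.
\]
With $\Upsilon=\Upsilon_{\theta\tau}$ we get $\P(\lambda)=|\langle\J_\lambda,\Upsilon\rangle|^2$. The Weyl operator $WG=\Upsilon\cdot G[p-\theta\tau]$ is unitary, sends $1$ to $\Upsilon$, and satisfies $W^*p_{\pm k}W=p_{\pm k}+\theta\tau_k$.

Let $V_m$ be the span of the $\J_\lambda$ with $\lambda_1\leq m$. Jack functions are triangular in the monomial basis for the dominance order. Hence $V_m$ consists of the symmetric functions of degree at most $m$ in each variable, that is, of those $G$ for which $G[p_k+z^k]$ has degree at most $m$ in $z$. In particular $V_m$ is stable under all $p_{-k}$. The squared norm of the projection of $\Upsilon$ on $\overline{V_m}$ is $\P(\lambda_1\leq m)$.

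\paragraph{The Lax operator.}
Let $H^2$ be the Hardy space of the unit disc, with basis $e_j=z^j$, $j\geq0$. Put $Se_j=e_{j+1}$ and $De_j=je_j$, and write $T(\cdot)$ for Toeplitz operators, with $z=e^{i\phi}$. On $\cF\otimes H^2$ define
\[
L=(\alpha-1)D+\sum_{k\geq1}\big(p_{-k}S^k+p_kS^{*k}\big).
\]
It is symmetric and preserves the total degree $N=\deg+D$, whose eigenspaces are finite-dimensional. So it is essentially self-adjoint on polynomial vectors. We regard $g\in H^2$ also as the map $G\mapsto G\otimes g$.

We use the theorem of Nazarov and Sklyanin \cite{ns} in the following form (see also \cite{moll}). For $\zeta\notin\R$, and any $r$ with $\lambda_{r+1}=0$,
\begin{equation}\label{eq:NS}
e_0^*(\zeta-L)^{-1}e_0\,\J_\lambda=G_\lambda(\zeta)\,\J_\lambda,\qquad G_\lambda(\zeta)=\frac1{\zeta+r}\prod_{i=1}^r\frac{\zeta-\alpha\lambda_i+i}{\zeta-\alpha\lambda_i+i-1}.
\end{equation}
Here $G_\lambda(\zeta)=\int\mathfrak m_\lambda(\dx y)/(\zeta-y)$ for a probability measure $\mathfrak m_\lambda$, Kerov's transition measure.

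\begin{lem}\label{lem:lax}
\begin{enumerate}
\item[(i)] We have $-N\leq L\leq\alpha N$.
\item[(ii)] If $\Psi\in V_m\otimes\operatorname{span}(e_0,\dots,e_j)$, then $\langle\Psi,L\Psi\rangle\leq\alpha(m+j)\|\Psi\|^2$.
\item[(iii)] On vectors of total degree at most $r$, the norm of $[L,S^j]$ is at most $|\alpha-1|j+\sqrt{\alpha j(r+j)}$.
\end{enumerate}
\end{lem}

\begin{proof}
In total degree $r$, the map $G\otimes e_j\mapsto x_0^jG(x_0,\dots,x_r)$ is injective. As in \cite{sv}, it turns $L$ into the Dunkl-type operator
\[
\alpha x_0\frac{\partial}{\partial x_0}+\sum_{i=1}^r\frac{x_i}{x_0-x_i}(1-s_{0i}),
\]
where $s_{0i}$ exchanges $x_0$ and $x_i$. Indeed, the first term gives $\alpha D+\sum p_{-k}S^k$ and the second gives $\sum p_kS^{*k}-D$.

Order the monomials $x_0^{a_0}\cdots x_r^{a_r}$ by dominance of their sorted exponents, and then by $a_0$. The operator is triangular, with diagonal entries $\alpha a_0-\#\{i:a_i>a_0\}$. This gives (i). It also preserves the polynomials of degree at most $m+j$ in each variable, and its eigenvalues on them are at most $\alpha(m+j)$. Since $L$ is self-adjoint, (ii) follows.

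For (iii), we have $S^{*j}LS^j=L+(\alpha-1)j$, so that
\[
[L,S^j]=(\alpha-1)jS^j+(1-S^jS^{*j})LS^j.
\]
The last term has $j$ components, along $e_0,\dots,e_{j-1}$. Each is obtained by applying the row operator $(p_1,p_2,\dots)$, whose squared norm is at most $\alpha(r+j)$ because $\sum p_kp_{-k}=\alpha\deg$.
\end{proof}

We rescale by setting
\[
x=D/\ell,\qquad M=N/\ell,\qquad B=L/\ell,\qquad K=T(\kappa).
\]
The identity $W^*LW=L+\theta T(v)$ holds on polynomial vectors. These form a core for the right-hand side, so it holds between self-adjoint operators. Hence
\[
\cL:=W^*\,\frac{L-b\theta}{\ell}\,W=B-K .
\]

\paragraph{Toeplitz estimates.}
The derivative of $b-v$ is $O(|\phi|^{2n-1})$ on bounded subsets of $\mathbb C$. By Young's inequality, for real $\omega,a$ with $|\omega|\leq\pi\ell$ and $|a|\leq\ell$,
\begin{equation}\label{eq:sector}
\Re\kappa\Big(\frac{\omega-ia}\ell\Big)\geq c\,\omega^{2n}-Ca^{2n},\qquad\Big|\kappa\Big(\frac{\omega-ia}\ell\Big)\Big|\leq C(\omega^{2n}+a^{2n}).
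\end{equation}
Let $R$ be the degree of $v$. For $E>0$, the Fej\'er--Riesz theorem gives $E+\kappa=|q_E|^2$, where $q_E(z)=q_E(0)\prod_{k=1}^R(1-z/z_k)$ with $q_E(0)>0$ and $|z_k|>1$. Writing $1/q_E=\sum r_iz^i$, with $r_i$ real, we have
\begin{equation}\label{eq:WH}
(K+E)^{-1}=T(1/q_E)\,T(1/q_E)^*=\sum_{i,j\geq0}r_ir_j\,S^iS^{*j}.
\end{equation}
Define $\gamma>0$ and $w\in H^2$ by
\[
\gamma^2=\exp\int_{-\pi}^\pi\log\kappa\,\frac{\dx\phi}{2\pi},\qquad w=\ell^{1/2}\gamma\,e_0 .
\]
Then $\gamma$ is a constant multiple of $\ell^n$. The same formula with $E+\kappa$ in place of $\kappa$ gives $q_E(0)^2$. So $\gamma/q_E(0)$ is at most $1$, and it tends to $1$ for fixed $E$. Moreover
\begin{equation}\label{eq:Rw}
(K+E)^{-1}w=\frac{\ell^{1/2}\gamma}{q_E(0)}\cdot\frac1{q_E}.
\end{equation}
We embed $H^2$ in $L^2(\R_+)$ by $e_j\mapsto\ell^{1/2}\mathbf 1_{[j/\ell,(j+1)/\ell)}$, extending operators by zero.

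\begin{lem}\label{lem:toep}
\begin{enumerate}
\item[(i)] If $0\leq a\leq\ell/2$ and $E\geq C(1+a)^{2n}$, then $\|e^{ax}(K+E)^{-1}w\|^2\leq CE^{h-2}$.
\item[(ii)] Fix $A,T>0$. For $0\leq a\leq A$ and $0<s\leq T$,
\[
\|e^{ax}e^{-sK}e^{-ax}\|\leq e^{Ca^{2n}s},\qquad\|e^{ax}e^{-sK}w\|\leq C_{A,T}\,s^{-h/2}.
\]
\item[(iii)] Fix $\delta>0$, and let $E$ range over a compact subset of $(0,\infty)$. For $\theta$ large and $0\leq a\leq(1-\delta)\sigma E^{1/2n}$, we have $\sum|r_i|e^{ai/\ell}\leq C_\delta E^{-1/2}$. The constant does not depend on the compact set.
\item[(iv)] As $\theta\to\infty$, $e^{-sK}\to e^{-sK_\infty}$ strongly and $e^{-sK}w\to u_s$. Also, $\|(K+1)^{-1}w\|$ is bounded and $\langle w,(K+1)^{-1}w\rangle\sim\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{eq:sector}, $|z_k|\geq e^{2a/\ell}$ for all $k$. Hence $|q_E(e^{a/\ell}z)|\geq2^{-R}|q_E(z)|$ for $|z|=1$. By \eqref{eq:Rw}, the squared norm is at most $C\int_\R(E+c\,\omega^{2n})^{-1}\dx\omega\leq CE^{h-2}$.

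(ii) The operator $K_a=e^{ax}Ke^{-ax}$ is Toeplitz with symbol $\kappa(\phi-ia/\ell)$. By \eqref{eq:sector}, the numerical range of $K_a+Ca^{2n}$ lies in a fixed sector of half-angle less than $\pi/2$. This gives the first bound. It also gives $\|(K_a+E)e^{-sK_a}\|\leq C_{A,T}/s$ for $E=C(1+A)^{2n}+1/s$. Together with (i), this proves the second bound.

(iii) Let $\zeta_1,\dots,\zeta_n$ be the roots of $(-1)^n\zeta^{2n}+E$ with positive real part. They satisfy $\Re\zeta_k\geq\sigma E^{1/2n}$. By Hurwitz's theorem, $n$ of the roots of $q_E$ are $z_k=\exp((\zeta_k+o(1))/\ell)$, and the others stay away from the unit circle. Therefore
\[
\sum|r_i|e^{ai/\ell}\leq\gamma^{-1}\prod_k\big(1-e^{a/\ell}/|z_k|\big)^{-1}\leq C\ell^{-n}\big(\ell\,\delta^{-1}E^{-1/2n}\big)^n.
\]

(iv) Take $E=1$. The location of the roots gives $q_1(e^{i\omega/\ell})\to\prod_k(\zeta_k-i\omega)$ locally uniformly. The constant in front is $1$, because it is positive and $|q_1|^2\to1+\omega^{2n}$.

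The operator $Q=\prod_k(\frac{\dx}{\dx x}+\zeta_k)$ is a bijection from the Sobolev space $H_0^n(\R_+)$ to $L^2(\R_+)$, and $K_\infty+1=Q^*Q$. Its inverse is the convolution with the function $g$ such that $\int g(x)e^{i\omega x}\dx x=\prod_k(\zeta_k-i\omega)^{-1}$.

Bounded pointwise convergence of Fourier multipliers shows that $T(1/q_1)\to Q^{-1}$ strongly, and likewise for the adjoints. So $(K+1)^{-1}\to(K_\infty+1)^{-1}$ strongly, and the same holds for all continuous functions of $K$ that vanish at infinity. By \eqref{eq:Rw}, $(K+1)^{-1}w\to g$ in $L^2$, since the Fourier transforms converge pointwise and the norms converge.

It follows that $e^{-sK}w\to(K_\infty+1)e^{-sK_\infty}g$. This vector is $u_s$, because $\langle g,Q^*Qf\rangle=(Qf)(0)=f^{(n)}(0)$ on the domain of $K_\infty$. Finally, $\langle w,(K+1)^{-1}w\rangle=\ell\gamma^2/q_1(0)^2\sim\ell$.
\end{proof}

\section{Proof of convergence}\label{sec:proof}

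Let $\nu_\theta$ be the image of $\ell\gamma^2\mathfrak m_\lambda$ under $y\mapsto(y-b\theta)/\ell$, and let $X(t)=\int e^{t\xi}\nu_\theta(\dx\xi)$. We first prove that the random measure $\nu_\theta$ converges. We then show that it asymptotically counts the parts of $\lambda$.

\paragraph{A uniformly convergent expansion.}
Put $\|\Psi\|_a=\|e^{aM}\Psi\|$, and use the same notation on $\cF$, with $M=\deg/\ell$. Rescaling the $p_k$ by $\sqrt\alpha$ identifies $L$ with $(\alpha-1)D+\sqrt\alpha\,L_1$, where $L_1$ is the Lax operator at $\alpha=1$. So Lemma~\ref{lem:lax}(i) gives
\begin{equation}\label{eq:loss}
\|B\Psi\|_a\leq C_0\,\delta^{-1}\|\Psi\|_{a+\delta},\qquad C_0=|\alpha-1|+|\alpha|^{1/2}.
\end{equation}
In this form the bound also holds for complex $\alpha$. We use it as in Ovsyannikov's proof of the Cauchy--Kovalevskaya theorem: when $B$ occurs $m$ times, each occurrence is charged a loss $\delta/m$.

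Fix $\theta$, and let $\Psi$ have all its norms finite. The operator $K$ is bounded for each norm, and $\delta$ may be taken arbitrarily large. Hence the exponential series of $t(B-K)$ applied to $\Psi$, expanded into words, converges absolutely in each norm. Regrouping the words gives $\mathbf X(t):=w^*e^{t\cL}w=\sum_{m\geq0}\mathbf X_m(t)$, where
\[
\mathbf X_m(t)=\int_{s_0+\dots+s_m=t}w^*e^{-s_0K}Be^{-s_1K}\cdots Be^{-s_mK}w\;\dx s_1\cdots\dx s_m .
\]
The first term is the scalar $X_0(t)=\|e^{-tK/2}w\|^2$. By \eqref{eq:NS}, $W\mathbf X(t)W^*$ multiplies the coefficient of $\J_\lambda$ by the value of $X(t)$ at $\lambda$. Thus
\begin{equation}\label{eq:mom}
\E\prod_{i=1}^kX(t_i)=\sum_{\mathbf m}\big\langle1,\mathbf X_{m_1}(t_1)\cdots\mathbf X_{m_k}(t_k)1\big\rangle .
\end{equation}

We now bound the terms uniformly in $\theta$. For $m\geq1$, since $h<2$, the integral of $(s_0s_m)^{-h/2}$ over the simplex is finite and equals $t^{m-h}\,\Gamma(1-h/2)^2/\Gamma(m+1-h)$. Also $m^m/\Gamma(m+1-h)\leq C3^m$. So \eqref{eq:loss} and Lemma~\ref{lem:toep}(ii) give, for $m\geq0$, $t\leq T$ and $0\leq a<a+\delta\leq A$,
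\begin{equation}\label{eq:key}
\|\mathbf X_m(t)G\|_a\leq C_{A,T}\;t^{-h}\,(3C_0t/\delta)^m\,\|G\|_{a+\delta}.
\end{equation}
Choose $\delta=6C_0t_i$ for the $i$-th factor in \eqref{eq:mom}. If $\sum t_i\leq T$, we obtain
\begin{equation}\label{eq:term}
\big|\big\langle1,\mathbf X_{m_1}(t_1)\cdots\mathbf X_{m_k}(t_k)1\big\rangle\big|\leq\prod_{i=1}^kC_T\,t_i^{-h}\,2^{-m_i}.
\end{equation}
Choosing $\delta=6C_0$ instead, and summing \eqref{eq:key} over $m\geq1$, gives
\begin{equation}\label{eq:L2}
\big(\E|X(t)-X_0(t)|^2\big)^{1/2}\leq Ct^{1-h},\qquad0<t\leq1 .
\end{equation}

\paragraph{The limit of each term.}
Expand a term of \eqref{eq:mom} by Wick's theorem. Each factor $B$ either contributes $(\alpha-1)x$ or is paired with another one. A pair contributes $S^k$ on the left and $S^{*k}$ on the right, with weight $\alpha k/\ell^2$, summed over $k\geq1$. The result is \eqref{eq:Z} with $K$ for $K_\infty$, with $e^{-sK}w$ for $u_s$, and with Riemann sums in $y=k/\ell$.

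To dominate the integrand, put $a_j=j/|\mathbf m|$ and estimate the $j$-th letter $O$ by $\|e^{a_{j-1}x}Oe^{-a_jx}\|$. This norm is at most $|\mathbf m|$ for $O=x$, at most $e^{a_{j-1}y}$ for $O=S^k$, and at most $e^{-a_jy}$ for $O=S^{*k}$. Each pair therefore yields a factor $e^{-y/|\mathbf m|}$. The singularities in the variables $s_j$ are integrable by Lemma~\ref{lem:toep}(ii).

The integrand converges pointwise by Lemma~\ref{lem:toep}(iv). The unbounded letter $x$ is harmless here, since it acts on vectors that converge in $L^2$ and are bounded in an exponentially weighted norm. So the term converges to $\cZ_{\mathbf m}$, and \eqref{eq:term} gives
\begin{equation}\label{eq:momlim}
\lim_{\theta\to\infty}\E\prod_{i=1}^kX(t_i)=\cZ(t_1,\dots,t_k)\leq\prod_{i=1}^k2C_T\,t_i^{-h}.
\end{equation}
Each $\cZ_{\mathbf m}$ is a polynomial in $\alpha$, and \eqref{eq:term} holds locally uniformly in $\alpha\in\mathbb C$. Hence $\cZ$ is entire in $\alpha$.

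\paragraph{The moment problem.}
By \eqref{eq:momlim}, the measures $\nu_\theta$ are tight for the vague topology. We have
\[
\int_{|\xi|>r}e^{t\xi}\,\dx\nu_\theta\leq e^{-tr/2}\big(X(t/2)+X(3t/2)\big),
\]
and all moments are bounded. So every subsequential limit $\nu$ satisfies $\E\prod_i\int e^{t_i\xi}\dx\nu=\cZ(t_1,\dots,t_k)$. These Laplace transforms determine the measures $\E\,\nu^{\otimes k}$.

Let $f\geq0$ be continuous with compact support. Then $f(\xi)\leq Ce^{\xi/k}$ for all $k\geq1$, so \eqref{eq:momlim} with $t_i=1/k$ and $T=1$ gives $\E\,\nu(f)^k\leq C^kk^{hk}$. Since $h<2$, Carleman's criterion for the Stieltjes moment problem determines the law of $\nu(f)$, and therefore that of $\nu$. Thus $\nu_\theta\to\nu$ in distribution, and the law of $\nu$ is characterized by $\cZ$.

By scaling, $\|u_{t/2}\|^2=ct^{-h}$. Passing to the limit in \eqref{eq:L2}, we find that $t^h\int e^{t\xi}\dx\nu\to c$ in probability as $t\to0$. So $\nu$ almost surely has infinite mass. It has finite mass on every half-line $[s,\infty)$.

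\paragraph{From the transition measure to the parts.}
Fix $z$ with $\Im z>0$, and put
\[
g_\theta=\ell\gamma^2G_\lambda(b\theta+\ell z)=\frac1\ell\int\frac{\nu_\theta(\dx\xi)}{z-\xi}.
\]
We claim that $g_\theta\to1$ in probability. Integrate the identity
\[
\frac1{z-\xi}=\int_0^1e^{-t(z-\xi)}\dx t+\frac{e^{\xi-z}}{z-\xi}
\]
against $\nu_\theta$ and against the spectral measure of $-K$ at $w$. This gives
\[
\big|\ell g_\theta-\langle w,(z+K)^{-1}w\rangle\big|\leq C_z\Big(\int_0^1|X(t)-X_0(t)|\,\dx t+X(1)+X_0(1)\Big).
\]
The right-hand side is bounded in $L^2$ by \eqref{eq:L2}. By the resolvent identity and Lemma~\ref{lem:toep}(iv),
\[
\langle w,(z+K)^{-1}w\rangle=\langle w,(1+K)^{-1}w\rangle+O(1)\sim\ell.
\]
The claim follows.

Let $\rho_\theta$ be the image under $y\mapsto(y-b\theta)/\ell$ of Lebesgue measure on $\bigcup_{i\geq1}[\alpha\lambda_i-i,\alpha\lambda_i-i+1]$. Let $P_z(\xi)=-\Im(z-\xi)^{-1}$. Taking imaginary parts in the definition of $g_\theta$, and arguments in the product \eqref{eq:NS}, gives the exact identities
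\[
\nu_\theta(P_z)=-\ell\,\Im g_\theta,\qquad\rho_\theta(P_z)=-\ell\,\arg g_\theta ,
\]
with $\arg g_\theta\in(-\pi,0)$. By the claim, their ratio tends to $1$ in probability.

The bound $\E X(1/r)\leq Cr^h$ gives $\E\nu_\theta([-r,\infty))\leq Cr^h$ for $r\geq1$. So $\nu_\theta(P_z)$ is tight, and $\rho_\theta(P_z)-\nu_\theta(P_z)\to0$ in probability. Poisson kernels span a dense subspace of the continuous functions on a circle. Hence, for any $\varepsilon>0$, a continuous compactly supported $f$ differs from a finite linear combination of the $P_z$ by at most $\varepsilon P_i$. We conclude that $\rho_\theta\to\nu$.

Moving mass by at most $1/\ell$ turns $\rho_\theta$ into the counting measure of the points $(\alpha\lambda_i-i-b\theta)/\ell$. These counting measures therefore converge to $\nu$. In particular $\nu=\sum\delta_{\xi_i}$, with $\xi_1\geq\xi_2\geq\cdots$ tending to $-\infty$.

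It remains to exclude that points escape to $+\infty$. By \eqref{eq:NS},
\[
\mathfrak m_\lambda(\{\alpha\lambda_1\})=\frac1{\alpha\lambda_1+r}\prod_{i=2}^r\Big(1+\frac1{\alpha(\lambda_1-\lambda_i)+i-1}\Big)\geq\frac1{\alpha\lambda_1+1}.
\]
Recall that $\ell\gamma^2=c\theta$. If $\xi=(\alpha\lambda_1-b\theta)/\ell$ is positive, we get $X(1)\geq ce^\xi/(1+\xi)$. So the positive part of $\xi$ is tight. This proves Theorem~\ref{thm:edge}.\qed

\begin{proof}[Proof of Proposition~\ref{prop:special}]
For $\beta=2$ and the parameters of Example~\ref{ex:min}, the edge theorem of \cite{bbwlong} states that the distribution function of $(\lambda_1-b\theta)/(d\theta)^{1/(2n+1)}$ converges to $F(2n+1;\cdot)$. This gives the first assertion.

Let $n=1$ and $\beta\geq1$. By \cite[Theorem~6.3]{gh}, under the Jack--Plancherel measure on partitions of $r$, the variables $(\alpha\lambda_i-2\sqrt{\alpha r})/(\alpha r)^{1/6}$ converge jointly to the Airy$_\beta$ process. The measure of Example~\ref{ex:planch} is the mixture in which $r$ is Poisson with mean $\theta^2/\alpha$. Then $\sqrt{\alpha r}-\theta$ is tight, and the second assertion follows for $\alpha\leq2$.

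For any $\beta>0$, the trace formula of Gorin and Shkolnikov \cite{gs} expresses $\sum_je^{t\xi_j}$, for the Airy$_\beta$ process, as an integral over paths of $\exp(\beta^{-1/2}\int\mathfrak l\,\dx\mathsf W)$. Here $\mathfrak l$ is the local time of the path, $\mathsf W$ is a Brownian motion, and the measure on paths is positive and independent of $\beta$. By Tonelli's theorem, the left-hand side of \eqref{eq:laplace} for this process is a power series in $\alpha$ with nonnegative coefficients. It agrees with the entire function $\cZ$ on $(0,2]$, hence for all $\alpha>0$. Since \eqref{eq:laplace} characterizes the law, the proof is complete.
\end{proof}

\section{Proof of the tail asymptotics}\label{sec:tails}

Throughout this section we let $\theta\to\infty$ first and $s\to\infty$ afterwards. We write $z=e^{i\omega/\ell}$ and
\[
U(z)=\theta\sum_k\frac{\tau_kz^k}{\alpha k},\qquad\text{so that}\qquad z\partial_z\big(U(z)-U(1/z)\big)=\frac{b\theta-\ell\kappa(\omega/\ell)}\alpha .
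\]

\paragraph{An obstacle problem.}
For an even real function $\Phi$ on $\R$, put $\hat\Phi(y)=\frac1{2\pi}\int\Phi(\omega)e^{-iy\omega}\dx\omega$. Let $|\partial|$ be the Fourier multiplier $|y|$, and let
\[
\mathcal Q(\Phi)=\int_0^\infty y\,\hat\Phi(y)^2\,\dx y=\frac1{4\pi}\int\Phi\,|\partial|\Phi\,\dx\omega .
\]
The image of the semicircle $(r^2-\omega^2)_+^{1/2}$ under $|\partial|$ equals $1$ for $|\omega|<r$, and $1-|\omega|(\omega^2-r^2)^{-1/2}$ for $|\omega|>r$. Let $\Phi_*$ be the average of these semicircles over $r\in[0,r_*]$, with distribution function $(r/r_*)^{2n}$, where
\[
r_*^{2n}=\int_0^1\frac{2n\,y^{2n-1}}{\sqrt{1-y^2}}\,\dx y=4^n\binom{2n}n^{-1}.
\]
Then $|\partial|\Phi_*$ is continuous and vanishes at infinity. It satisfies $|\partial|\Phi_*\geq1-\omega^{2n}$, with equality on the support of $\Phi_*$. If $r,r'$ are independent with the above distribution, then
\[
c_n:=\mathcal Q(\Phi_*)=\frac18\,\E\min(r,r')^2=\frac{n^2}{(n+1)(2n+1)}\binom{2n}n^{-1/n},\qquad\int(1-\omega^{2n})\Phi_*\frac{\dx\omega}{2\pi}=2c_n .
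\]

Fix $\delta\in(0,\frac14)$. Convolve $\Phi_*$ with a sufficiently narrow even Schwartz probability density whose Fourier transform has compact support. We obtain a Schwartz function $\Phi\geq0$, with $\hat\Phi$ compactly supported, such that
\begin{equation}\label{eq:Phi}
\mathcal Q(\Phi)\leq c_n,\qquad\int(1-\omega^{2n})\Phi\,\frac{\dx\omega}{2\pi}\geq2c_n-\delta,\qquad|\partial|\Phi\geq1-\delta-\omega^{2n}.
\end{equation}
For $s\geq1$ put $\Phi_s(\omega)=\alpha^{-1}s^h\,\Phi(s^{-1/2n}\omega)$, and
\begin{equation}\label{eq:mu}
\mu(\phi)=\sum_{k\in\Z}\Phi_s\big(\ell(\phi+2\pi k)\big)=\sum_k\mu_ke^{ik\phi},\qquad\mu_k=\ell^{-1}\hat\Phi_s(k/\ell).
\end{equation}
This is a nonnegative trigonometric polynomial of degree $j\leq C_\delta\ell$. As $\theta\to\infty$, we have $\sum_{k\geq1}k\mu_k^2\to\alpha^{-2}s^{2h}\mathcal Q(\Phi)$.

\paragraph{Left tail, upper bound.}
Let $m=\lfloor(b\theta-s\ell)/\alpha\rfloor$ and $A=\sum_{k\geq1}\mu_kp_{-k}$. Write $\mu=|g|^2$, with $g$ a polynomial of degree $j$. For a unit vector $G\in V_m$,
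\[
\langle G\otimes g,L(G\otimes g)\rangle=(\alpha-1)\langle g,Dg\rangle+2\Re\langle G,AG\rangle .
\]
Lemma~\ref{lem:lax}(ii) therefore gives $2\Re\langle G,AG\rangle\leq(\alpha m+(\alpha+1)j)\mu_0$. Since $A$ preserves $V_m$, it follows that
\[
\|e^AG\|^2\leq\exp\big((\alpha m+(\alpha+1)j)\mu_0\big).
\]
We also have
\[
\|e^{A^*}G\|^2=e^{\alpha\sum_{k\geq1}k\mu_k^2}\,\|e^AG\|^2,\qquad\langle\Upsilon,e^{A^*}G\rangle=e^{\theta\sum_{k\geq1}\tau_k\mu_k}\langle\Upsilon,G\rangle .
\]
Applying Cauchy--Schwarz and taking the supremum over $G$, we get
\[
\log\P(\lambda_1\leq m)\leq\int_{-\pi}^\pi\big(\alpha m+(\alpha+1)j-\theta v\big)\mu\,\frac{\dx\phi}{2\pi}+\alpha\sum_{k\geq1}k\mu_k^2 .
\]
Here $\alpha m-\theta v\leq\ell(\kappa-s)$. Letting $\theta\to\infty$ gives
\[
\log\P(\xi_1<-s)\leq\frac{s^{2h}}\alpha\Big(\int(\omega^{2n}-1)\Phi\,\frac{\dx\omega}{2\pi}+\mathcal Q(\Phi)+\frac{C_\delta}s\Big)\leq-\frac{s^{2h}}\alpha\Big(c_n-\delta-\frac{C_\delta}s\Big).
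\]

\paragraph{Left tail, lower bound.}
Keep the same $m$. Let $P$ be a polynomial of degree at most $m$, with $P(0)=1$ and no zero in the closed unit disc. Then $\prod_iP(x_i)$ is a multiple of a coherent vector, and it lies in $\overline{V_m}$. The overlap formula for coherent vectors gives
\begin{equation}\label{eq:poly}
\P(\lambda_1\leq m)\geq\exp\big(-\alpha\,\mathcal D(\log P-U)\big),\qquad\mathcal D\Big(\sum a_kz^k\Big):=\sum k|a_k|^2 .
\end{equation}
Now define $\mu$ by \eqref{eq:mu} with $s'=(1+4\delta)s$ in place of $s$, and let $\tilde U=U-\sum_{k\geq1}\mu_kz^k$. We construct $P$ as a small correction of $e^{\tilde U}$. The construction is a smoothed version of the Hankel operator iteration familiar from the Borodin--Okounkov formula \cite{bok}.

Let $f=z^{-m}e^{\tilde U(z)-\tilde U(1/z)}$, so that $|f|=1$ on the unit circle. For $|\Re\omega|\leq\pi\ell$ and $|\Im\omega|\leq1$,
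\begin{equation}\label{eq:logf}
\frac\alpha\ell\,z\partial_z\log f=s-\kappa(\omega/\ell)-s'\,(|\partial|\Phi)(s'^{-1/2n}\omega)+o(1).
\end{equation}
For $s$ large, the real part of \eqref{eq:logf} is at most $-c(s+|\omega|^{2n})$, with $c$ depending on $\delta$. For $|\omega|\geq Cs^{1/2n}$ this follows from \eqref{eq:sector}, because $|\partial|\Phi$ is bounded in a strip. For smaller real $\omega$, \eqref{eq:Phi} gives the bound $-2\delta s+o(1)$, and moving off the real axis changes it by $O(s^{1-1/2n})$. Integrating radially, we find
\begin{equation}\label{eq:fsmall}
|f|\leq e^{-c(s+|\Re\omega|^{2n})}\qquad\text{on }|z|=e^{1/\ell}.
\end{equation}

For a function $y$ on the unit circle, put
\[
\|y\|_*=\sum_{j=0}^{n+1}\sum_{k\in\Z}\Big(1+\frac{|k|}\ell\Big)\,\Big|[z^k]\big(\ell(1-z)\big)^jy\Big| .
\]
This norm is submultiplicative, and $|y|+|\partial_\omega y|\leq C\|y\|_*(1+|\omega|)^{-n-1}$ for $|\omega|\leq\pi\ell$.

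Let $\eta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Let $\eta^\pm$ multiply the coefficient of $z^k$ by $\eta(\pm k/\ell)$. These operators and complex conjugation are bounded for $\|\cdot\|_*$, uniformly in $\ell$. Let $f^\sharp$ be obtained from $f$ by multiplying the coefficient of $z^k$ by $\eta(k/\ell+2)$. Cauchy's formula and \eqref{eq:fsmall} give $\|f^\sharp\|_*\leq Ce^{-cs}$. So, for $s$ large, the equation
\[
y=-\eta^+f^\sharp+\eta^+\Big(f^\sharp\,\eta^-\big(\overline{f^\sharp}\,y\big)\Big)
\]
has a solution with $\|y\|_*\leq Ce^{-cs}$, by contraction. This solution has only frequencies $k\geq-\ell$. Therefore only the coefficients of $f^\sharp$ with $k\geq-2\ell$ enter, and each occurrence of $f^\sharp$ may be replaced by $f$.

Put $\psi=\bar fy-\eta^-(\bar fy)$. It has only positive frequencies. By the equation for $y$, the function $f(1+\psi)=f+y-f\eta^-(\bar fy)$ has only negative frequencies. Hence
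\[
P:=e^{\tilde U}(1+\psi)=z^me^{\tilde U(1/z)}f\,(1+\psi)
\]
is a polynomial of degree at most $m$, with $P(0)=1$.

On the unit circle, \eqref{eq:logf} gives $|\partial_\omega f|\leq C(s+\omega^{2n})$. So
\[
|\psi|\leq Ce^{-cs}(1+|\omega|)^{-n-1},\qquad|\partial_\omega\psi|\leq Cse^{-cs}(1+|\omega|)^{n-1}.
\]
For $s$ large, $P$ thus has no zero in the closed disc, and $\mathcal D(\log(1+\psi))\leq C\int|\psi||\partial_\omega\psi|\,\dx\omega\leq1$. Now \eqref{eq:poly} yields
\[
\log\P(\xi_1\leq-s)\geq-\alpha\big(\alpha^{-1}s'^{\,h}c_n^{1/2}+1\big)^2 .
\]
Since $\delta$ is arbitrary and $1/\alpha=\beta/2$, this proves \eqref{eq:left}.

\paragraph{Right tail, lower bound.}
Now let $m=\lceil(b\theta+s\ell)/\alpha\rceil$ and $\varrho=e^{-1/\ell}$. Fix integers $k>1/(2\alpha)$ and $k'>2nk+1/\alpha+1$, and put
\[
f(z)=z^{-m}e^{U(z)-U(1/z)}\Big(\frac{1-\varrho}{1-\varrho/z}\Big)^{k'},\qquad\Xi=\oint_{|z|=\sqrt\varrho}f(z)\exp\Big(\sum_j\frac{(z^j-\varrho^j)p_j}{\alpha j}\Big)\frac{\dx z}{2\pi iz}\in\cF .
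\]
Up to a constant, $\langle\J_\lambda,W\Xi\rangle$ equals $\oint f(z)e^{-U(z)}\J_\lambda[z^j-\varrho^j+\theta\tau_j]\,\dx z/z$. If $\lambda_1<m$, the integrand is holomorphic outside the contour and is $O(z^{-2})$ at infinity. So $W\Xi$ is orthogonal to $V_{m-1}$, and
\[
\P(\lambda_1\geq m)\geq|\langle1,\Xi\rangle|^2/\|\Xi\|^2 .
\]

With $\tilde f=(1-\varrho z)^{1/\alpha}f$, the scalar product of coherent vectors gives
\[
\|\Xi\|^2=(1-\varrho^2)^{-1/\alpha}\sum_{j\geq0}\binom{j+1/\alpha-1}{j}\big|[z^{-j}]\tilde f\big|^2 .
\]
On the unit circle, the $\omega$-derivatives of $\tilde f$ of order at most $k$ are bounded by
\[
C\ell^{-1/\alpha}s^k(1+|\omega|)^{2nk+1/\alpha-k'}.
\]
Integration by parts gives $|[z^{-j}]\tilde f|\leq C\ell^{-1-1/\alpha}s^k(1+j/\ell)^{-k}$, and hence $\|\Xi\|^2\leq C\ell^{-2}s^{2k}$.

We compute $\langle1,\Xi\rangle=[z^0]f$ on the circle $|z|=e^{1/\ell}$. By \eqref{eq:sector} and dominated convergence,
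\[
\ell\,\langle1,\Xi\rangle\to I(s):=\int_{\R-i}\exp\Big(-\frac i\alpha\Big(\frac{\omega^{2n+1}}{2n+1}+s\omega\Big)\Big)\frac{\dx\omega}{2\pi(1+i\omega)^{k'}} .
\]
Thus $\P(\xi_1\geq s)\geq cs^{-2k}|I(s)|^2$.

Rescale $\omega$ by $s^{1/2n}$ and move the contour to $\Im\omega=-\sigma$. On this line, $\Im(\frac{\omega^{2n+1}}{2n+1}+\omega)$ tends to $-\infty$ at both ends. It is critical where $\omega^{2n}$ is real. At such a point $|\omega|\leq1$, and the value is $-\sigma(1+\frac{\omega^{2n}}{2n+1})$. The maximum is therefore $-\sigma/h$, attained only at the simple saddle points $\pm\cos\frac\pi{2n}-i\sigma$.

By the saddle-point method, $I(s)$ is a nonzero constant, times a power of $s$, times $e^{-\sigma s^h/(\alpha h)}$, times a last factor. This factor is $1+o(1)$ for $n=1$, and $\cos(cs^h+c')+o(1)$ for $n\geq2$. For $s$ large the cosine takes the value $1$ in $[s+1,s+2]$. By monotonicity,
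\[
\log\P(\xi_1>s)\geq-(1+o(1))\,\beta\sigma s^h/h.
\]

\paragraph{Right tail, upper bound.}
Fix $\delta\in(0,\frac14)$. Constants may now depend on $\delta$. Let $\chi_0$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1-2\delta]$ and to $0$ on $[1-\delta,\infty)$. For $\zeta\in[s,s+1]$, put
\[
Y=\zeta-B\chi_0(\alpha M/s),\qquad H(y)=(1-\delta)\sigma\int_0^y(s-\alpha y')_+^{1/2n}\chi_0(\alpha y'/s)\,\dx y' .
\]
The function $H$ is bounded, and $Y$ commutes with $M$. By Lemma~\ref{lem:lax}(i),
\begin{equation}\label{eq:Y}
\max(s-\alpha M,\delta s)\leq Y\leq Cs,\qquad0\leq H'(M)\leq(1-\delta)\sigma Y^{1/2n}.
\end{equation}
We need an estimate of Combes--Thomas type \cite{ct}. For $n\geq2$, a numerical range argument does not reach the rate $\sigma$. We use instead that $Y$ almost commutes with the resolvent of $K$.

\begin{lem}\label{lem:CT}
If $s$ is large, and $\theta$ is large in terms of $s$, then $e^M(K+Y)^{-1}e^{-M}$ and $e^{H(M)}(K+Y)^{-1}e^{-H(M)}$ have norm at most $1$.
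\end{lem}

\begin{proof}
The first operator is the inverse of $K_1+Y$, whose real part is at least $\delta s-C$ by \eqref{eq:sector}.

For the second, put $R^a_E=e^{aM}(K+E)^{-1}e^{-aM}$. By \eqref{eq:WH} and Lemma~\ref{lem:toep}(iii), $\|R_E^a\|\leq C/s$ whenever $\delta s\leq E\leq Cs$ and $0\leq a\leq(1-\delta)\sigma E^{1/2n}$. With the coefficients $r_i$ taken at $E=s$, put also
\[
\tilde R=e^{H(M)}(K+s)^{-1}e^{-H(M)}=\sum_{i,j}r_ir_j\,S^iS^{*j}\,e^{H(M+(i-j)/\ell)-H(M)} .
\]
The last exponential is at most $e^{a_*i/\ell}$, where $a_*=(1-\delta)\sigma s^{1/2n}$. Apply Lemma~\ref{lem:toep}(iii) with $\delta/2$. The weights $|r_ir_j|e^{a_*i/\ell}$ have total mass at most $C/s$, and this remains true after multiplying them by $\exp(cs^{1/2n}(i+j)/\ell)$. In particular $\|\tilde R\|\leq C/s$.

Let $\varepsilon>0$. Choose a finite family of operators $\chi=\chi_1(M/s)\chi_2(Y/s)$, with $\chi_1$ bounded and Lipschitz and $\chi_2\in C_c^\infty$, such that $\sum\chi^2=1$. We require that on the support of each $\chi$, the function $H'(M)$ varies by at most $\varepsilon s^{1/2n}$ and $Y$ by at most $\varepsilon s$. The functions $\chi_1,\chi_2$ can be chosen independently of $s$. For a given $\chi\neq0$, let $(a,E)$ be the value of $(H'(M),Y)$ at a point of the joint spectrum in its support.

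Write $y=i/\ell$. Lemma~\ref{lem:lax}(i) and (iii) give $\|[Y,S^i]\|\leq C(y+\sqrt{ys})$. Expanding $\chi_2$ as a Fourier integral, we get $\|[\chi,S^i]\|\leq C_\varepsilon(y/s+\sqrt{y/s})$, and the same bound holds for $S^{*i}$. Moreover $|H''|\leq Cs^{1/2n-1}$. Summing against the weights, we obtain
\[
\|[\chi,\tilde R]\|\leq C_\varepsilon s^{-3/2},\qquad\|(\tilde R-R_s^a)\mathbf 1_{\operatorname{supp}\chi}\|\leq C(\varepsilon+s^{-1})/s .
\]

Let $\Psi=e^{H(M)}(K+Y)^{-1}e^{-H(M)}\Psi_0$. Then $\Psi+\tilde R(Y-s)\Psi=\tilde R\Psi_0$. Applying $\chi$ gives
\[
\big\|\big(1+(E-s)R_s^a\big)\chi\Psi\big\|\leq\|\chi\tilde R\Psi_0\|+C(\varepsilon+s^{-1})\|\chi\Psi\|+C_\varepsilon s^{-1/2}\|\Psi\| .
\]
The operator on the left has inverse $1-(E-s)R_E^a$, whose norm is at most $C$ by \eqref{eq:Y}. Take $\varepsilon$ small and then $s$ large, square, and sum over $\chi$. This gives $\|\Psi\|\leq C\|\tilde R\Psi_0\|\leq\|\Psi_0\|$.
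\end{proof}

Write $w$ for $1\otimes w$, and let $g_\zeta=(K+Y)^{-1}w$ and $g^0=(K+s^2)^{-1}w$. Then
\[
g_\zeta=g^0+(K+Y)^{-1}(s^2-Y)g^0,\qquad\partial_\zeta g_\zeta=-(K+Y)^{-1}g_\zeta .
\]
Apply Lemma~\ref{lem:toep}(i) with $a=s^{1/2n}$, and then Lemma~\ref{lem:CT}. Both $g_\zeta$ and $\partial_\zeta g_\zeta$ have norm at most $Cs^2$ after multiplication by either $e^{H(M)}$ or $e^M$.

We have
\[
w=(\zeta-\cL)g_\zeta+\Delta_\zeta,\qquad\Delta_\zeta=B\big(1-\chi_0(\alpha M/s)\big)g_\zeta .
\]
Use the weight $e^{H(M)}$ on $\{M\leq s^2\}$ and the weight $e^M$ on $\{M>s^2\}$. With $H_*=H((1-2\delta)s/\alpha)$, which is $O(s^{3/2})$, we get
\[
\|\Delta_\zeta\|+\|\partial_\zeta\Delta_\zeta\|\leq Cs^4e^{-H_*}.
\]
Cut $(s,s+1]$ into $k$ equal intervals, with endpoints $\zeta_j$ and spectral projections $\Pi_j$ of $\cL$. Then
\[
\mathbf 1_{(s,s+1]}(\cL)\,w=\sum_j\Pi_j(\zeta_j-\cL)g_{\zeta_j}+\sum_j\Pi_j\Delta_{\zeta_j}.
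\]
By orthogonality, the first sum has norm $O(k^{-1/2})$ as $k\to\infty$. By summation by parts, the second has norm at most $Cs^4e^{-H_*}$.

By \eqref{eq:NS}, the spectral measure of $\cL$ at $w$ is $\E\nu_\theta$. Hence $\E\nu((s,s+1))\leq Cs^8e^{-2H_*}$ for all large $s$, where
\[
2H_*=(1-\delta)\,\beta\sigma s^h\int_0^{1-2\delta}(1-y)^{1/2n}\dx y .
\]
Cover $(s,\infty)$ by such intervals, use $\P(\xi_1>s)\leq\E\nu((s,\infty))$, and let $\delta\to0$. We obtain $\log\P(\xi_1>s)\leq-(1+o(1))\beta\sigma s^h/h$. This proves \eqref{eq:right}, and with it Theorem~\ref{thm:tails}.\qed

\section{Concluding remarks}\label{sec:conc}

The multicritical exponent $1/(2n+1)$ does not depend on a determinantal structure. It persists at every $\beta$, while the limit law changes. The two parameters enter \eqref{eq:Z} separately: $n$ fixes the operator $K_\infty$, and $\beta$ fixes the weights $\alpha$ and $\alpha-1$.

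Several questions are left open. We have assumed that the symbol has a single maximum. For $n\geq2$ and $\beta\neq2$, we have not shown that the limiting process is simple or that $F_\beta(2n+1;\cdot)$ is continuous. We know no random differential operator whose spectrum is this process when $n\geq2$, even at $\beta=2$. Finally, at $\beta=2$ the law of $\lambda_1$ is given by a Periwal--Shevitz unitary matrix integral \cite{bbw}. It would be interesting to relate the new laws to multicritical circular $\beta$-ensembles.

\end{document}
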